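\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{ithe}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\theoremstyle{remark}
\newtheorem{ques}[lemm]{Question}
\newtheorem{rema}[lemm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title[Perturbation of Brown measures]{Perturbation of Brown measures and limits of nilpotent operators in $\mathrm{II}_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the norm closure of the nilpotent operators in an arbitrary $\mathrm{II}_1$ factor: $T$ belongs to it exactly when the Fuglede--Kadison determinant of $T-z$ is at least $|z|$, with equality on the resolvent set. This is one case of a description of all Brown measures that small perturbations of a given operator can have, modelled on the Bochi--Bonatti description of perturbed Lyapunov spectra. We also show that algebraic operators are norm dense in every $\mathrm{II}_1$ factor.
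\end{abstract}

\maketitle

\section{Introduction}

\subsection{Perturbing the Spectrum of an Operator}

A small perturbation of a Hilbert space operator can make its spectrum collapse. The basic problem about this phenomenon, which goes back to the seventh problem of Halmos \cite{Ha}, is to recognize the norm limits of nilpotent operators. In the algebra $B(H)$ it was solved by Apostol, Foia\c{s} and Voiculescu \cite{AFV}: the spectrum and the essential spectrum must be connected and contain $0$, and all semi-Fredholm indices must vanish.

In a factor of type $\mathrm{II}_1$ there is no index, and new obstructions come from the trace $\tau$. Take for example a normal operator $N$ whose spectrum is the closed unit disc. In $B(H)$ it is always a limit of nilpotents \cite{He}. In a $\mathrm{II}_1$ factor this forces $\tau(N^k)=0$ for all $k\ge1$, and we will see that these equations are not sufficient. So the answer depends on how the spectrum is weighted.

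\begin{ques}\label{q.main}
Which elements of a $\mathrm{II}_1$ factor are norm limits of nilpotent elements of the factor?
\end{ques}

Some partial answers are known. An estimate of Apostol and Salinas \cite{AS} shows that quasinilpotent operators are such limits. Skoufranis \cite{Sk1} characterized the \emph{normal} limits of nilpotents in von Neumann algebras of types I and III. In type II he found restrictions but no characterization; he also found nonzero normal limits in UHF algebras \cite{Sk2}. As far as we know, Question~\ref{q.main} has remained open even for normal operators. We answer it for all operators and all $\mathrm{II}_1$ factors.

\subsubsection{The Brown Measure}
From now on $\cM$ is a $\mathrm{II}_1$ factor with normalized trace $\tau$. The \emph{Fuglede--Kadison determinant} of $T\in\cM$ is $\Delta(T)=\exp\tau(\log|T|)$. The \emph{potential} of a compactly supported measure $\nu$ on $\C$ is
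$$u_\nu(z)=\int\log|z-z'|\,d\nu(z').$$
Brown \cite{Br} showed that $u_T(z)=\log\Delta(T-z)$ is the potential of a probability measure $\mu_T$, now called the \emph{Brown measure}. It replaces the distribution of the eigenvalues of a matrix. Its support is contained in the spectrum $\sigma(T)$, and can be much smaller.

\subsubsection{Answer to Question~\ref{q.main}}

\begin{ithe}\label{t.nil}
An operator $T\in\cM$ is a norm limit of nilpotent elements of $\cM$ if and only if
$$\Delta(T-z)\ge|z|\ \text{ for all }z\in\C,\qquad \Delta(T-z)=|z|\ \text{ for all }z\notin\sigma(T).$$
\end{ithe}

An operator is \emph{algebraic} if it is annihilated by a nonzero polynomial. In $B(H)$, the limits of algebraic operators are the biquasitriangular ones \cite{Vo}. Here there is no obstruction:

\begin{ithe}\label{t.alg}
The algebraic operators are norm dense in $\cM$.
\end{ithe}

\subsubsection{Mixing Eigenvalues, or Lowering the Potential}
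Theorem~\ref{t.nil} is the case $\nu=\delta_0$ of a complete description of what perturbations can do to the Brown measure:

\begin{ithe}\label{t.main}
Let $T\in\cM$ and let $\nu$ be a compactly supported probability measure on $\C$. The following are equivalent:
\begin{itemize}
\item[(a)] $u_\nu\le u_T$ on $\C$, with equality outside $\sigma(T)$;
\item[(b)] there are $T_n\to T$ in norm such that $\mu_{T_n}\to\nu$ weakly;
\item[(c)] $T$ is a norm limit of operators whose Brown measure is exactly $\nu$.
\end{itemize}
If $\nu$ has finite support, then the operators in {\rm(c)} can be taken algebraic.
\end{ithe}

\subsection{Consequences}

For normal operators the criterion says that the spectral distribution is a Jensen measure for the origin:

\begin{coro}\label{c.normal}
A normal operator $N\in\cM$ is a limit of nilpotents if and only if $0\in\sigma(N)$ and $f(0)\le\int f\,d\mu_N$ for every function $f$ that is subharmonic near $\sigma(N)$.
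\end{coro}

\begin{coro}\label{c.examples}
An operator $T\in\cM$ is a limit of nilpotents in each of these cases:
\begin{itemize}
\item $\mu_T=\delta_0$, whatever the spectrum is;
\item $\sigma(T)$ is a disc centered at $0$ and $\mu_T$ is rotation invariant.
\end{itemize}
\end{coro}

The second case includes Voiculescu's circular operator, by \cite{HL}.

\subsection{Other Comments and Organization of the Paper}

The statement of Theorem~\ref{t.main} and the plan of its proof come from dynamics. Bochi and Bonatti \cite[Theorem~4]{BB} determined the Lyapunov spectra obtainable by perturbing the derivative along long periodic orbits. They are those majorized by the spectrum of the limit measure, with equality at the indices of the dominated splittings. For a rotation invariant measure we have $u_\nu(e^t)=\int\max(t,\log|z|)\,d\nu(z)$. So for such measures, comparing potentials amounts to majorization of the distributions of $\log|z|$. The resolvent set plays the part of the dominated splittings.

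We take three ideas from \cite{BB}. A majorization is broken into elementary transfers of mass. Each transfer is made in a diagonal block of a triangular form, so that the other blocks are unaffected. Finally, the bound given by semicontinuity is reached by small perturbations that remove cancellations. No theorem of \cite{BB} is applied directly.

Our main external tool is the work of Haagerup and Schultz \cite{HS}. Their triangular forms, like the finer ones of \cite{DSZ}, leave a remainder with Brown measure $\delta_0$, whose spectrum may be large. Controlling this remainder in norm is one of our tasks. Other borrowed ideas are credited where they are used.

Section~\ref{s.prelim} collects notation and elementary facts. Theorem~\ref{t.alg} is proved in Section~\ref{s.alg}. In Section~\ref{s.mix} we lower the potential of an algebraic operator, and in Section~\ref{s.sep} we raise the potential of an arbitrary one. Section~\ref{s.proof} proves Theorem~\ref{t.main}, and Section~\ref{s.corol} deduces the remaining statements.

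\section{Definitions and Notations}\label{s.prelim}

We write $\DD(z,r)$ for an open disc, $K_r$ for the closed $r$-neighborhood of a compact set $K$, and $|\mu|$ for the mass of a measure. All measures are positive and compactly supported.

\subsection{Triangular Forms}

Projections are identified with their ranges. The \emph{rank} of $X\in\cM$ is the trace of its range projection. It equals $\rank X^*$ and $1-\tau(\ker X)$. In particular, an element that is bounded below is invertible. We often make the following \emph{dimension count}: given a projection $p$ and operators $X_i$, there is a projection $q\le p$ with all $X_iq=0$ and with any prescribed trace up to $\tau(p)-\sum\rank X_i$.

A \emph{block} $pTp$ is regarded as an element of the $\mathrm{II}_1$ factor $p\cM p$. Its Brown measure is given mass $\tau(p)$. Statements about probability measures are applied to blocks after rescaling.

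We say that $T$ is \emph{triangular} with respect to orthogonal projections $p_1,\dots,p_k$ of sum $1$ if $p_iTp_j=0$ for $i>j$. The operators $T_i=p_iTp_i$ are its \emph{diagonal blocks}. The following facts are standard.
\begin{itemize}
\item $\mu_T=\sum\mu_{T_i}$ (see \cite{Br,HS}). Since $\cM$ is finite, the inverse of a triangular operator is triangular. So $\sigma(T)=\bigcup\sigma(T_i)$ and $\|(T_i-z)^{-1}\|\le\|(T-z)^{-1}\|$.
\item Changing every diagonal block by at most $\eps$ changes $T$ by at most $\eps$.
\item A partition of $\sigma(T)$ into compact sets gives a triangular form whose diagonal blocks have these spectra (Riesz). Conversely, if the $\sigma(T_i)$ are disjoint, then $T$ is similar in $\cM$ to $\bigoplus T_i$ (Sylvester--Rosenblum).
\item $T$ is algebraic if and only if it has a triangular form with scalar diagonal blocks. In that case $\supp\mu_T=\sigma(T)$. A triangular operator is algebraic if and only if its diagonal blocks are.
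\end{itemize}

\begin{lemm}\label{l.kernel}
{\rm(i)} Let $T$ be triangular, and let $\alpha$ be the sum of the Brown measures of some diagonal blocks that are algebraic. Then for some $n$,
\begin{equation}\label{e.kernel}
\alpha(\{z\})\le\tau\big(\ker(T-z)^n\big)\quad\text{for all }z.
\end{equation}
{\rm(ii)} If $T\in\cM$ and a finitely supported measure $\alpha$ satisfy \eqref{e.kernel}, then there is a $T$-invariant projection $p$ such that $pTp$ is algebraic with Brown measure $\alpha$.
\end{lemm}

\begin{proof}
(i) Take $z=0$, and suppose $T$ is triangular with respect to $p_1,p_2$. Let $k_1=\ker T_1^a\le p_1$ and $k_2=\ker T_2^b\le p_2$. Then $T^{a+b}$ maps $p_1+k_2$ into the range of $T_1^a$, which has trace $\tau(p_1)-\tau(k_1)$. Hence $\tau(\ker T^{a+b})\ge\tau(k_1)+\tau(k_2)$. Now refine the algebraic blocks into scalar ones and use induction.

(ii) For each atom $z$, choose a projection $v_z$ of trace $\alpha(\{z\})$ lying between two consecutive kernels of the powers of $T-z$. It is invariant. On $p=\bigvee v_z$, the operator $T$ is annihilated by $\prod(T-z)^n$. Its Riesz idempotents there are polynomials in $T$, and their ranges are the $v_z$.
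\end{proof}

In particular, the eigenvalues of an algebraic operator $A$ can be reordered: every measure $\alpha\le\mu_A$ is the Brown measure of the first block in some triangular form.

\begin{lemm}[Creating eigenvalues]\label{l.plant}
Let $z_1,\dots,z_m$ be points, possibly repeated, such that each $T-z_i$ sends some unit vector to a vector of norm less than $\eps$. For every small $t>0$ there are orthogonal projections $q_i$ of trace $t$ and an operator $T'$ such that
$$T'q_i=z_iq_i,\qquad\|T'-T\|\le\eps,\qquad\rank(T'-T)\le mt.$$
\end{lemm}

\begin{proof}
The spectral projection of $|T-z_i|$ for $[0,\eps)$ is nonzero. By the dimension count, we can successively choose $q_i$ under it so that $q_jq_i=0$ and $q_j(T-z_j)^*(T-z_i)q_i=0$ for $j<i$. The operators $(T-z_i)q_i$ then have orthogonal supports and orthogonal ranges. Subtract their sum from $T$.
\end{proof}

\subsection{Determinants and Potentials}

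The determinant is multiplicative, so similar operators have the same Brown measure. The function $\log\Delta$ is upper semicontinuous in norm, continuous at invertible elements, and plurisubharmonic \cite{FK,Br}. It is therefore pluriharmonic on the invertible elements, since $\log\Delta(X^{-1})=-\log\Delta(X)$. For a normal operator, the Brown measure is the spectral distribution.

We have $\nabla^2u_\nu=2\pi\nu$. For probability measures on a fixed compact set, weak convergence is equivalent to convergence of the potentials in $L^1_{\rm loc}$. An inequality between potentials that holds almost everywhere holds everywhere.

\subsection{The Matching Distance}

For measures of equal mass, let $d_\infty(\mu,\nu)$ be the least $r$ such that $\mu$ and $\nu$ have a coupling supported on $\{|z-z'|\le r\}$. Every measure of mass $\tau(p)$ is the distribution of a normal element of $p\cM p$. If two normal operators have distributions at distance less than $r$, then one has a unitary conjugate at distance less than $r$ from the other. To see this, discretize both and match projections of equal trace.

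\begin{lemm}\label{l.match}
Let $\mu$ be a probability measure with connected support $\Sigma$.
\begin{itemize}
\item[(i)] If probability measures $\rho_n$ converge weakly to $\mu$ and $\supp\rho_n\subset\Sigma_{o(1)}$, then $d_\infty(\rho_n,\mu)\to0$.
\item[(ii)] If $\alpha$ has finite support and $d_\infty(\alpha,\mu)<r$, then $d_\infty(\alpha',\mu)<r$ for every probability measure $\alpha'$ on $\supp\alpha$ that is close enough to $\alpha$.
\end{itemize}
\end{lemm}

\begin{proof}
(i) Moving mass by $o(1)$, we may suppose that $\rho_n$ lives on $\Sigma$. Fix $s>0$ and let $c=\inf_{x\in\Sigma}\mu(\DD(x,s/2))>0$. For large $n$ we have $\rho_n(F)\le\mu(F_s)+c$ for every nonempty closed $F\subset\Sigma$. If $F_{2s}\not\supset\Sigma$, then by connectedness some $x\in\Sigma$ is at distance $3s/2$ from $F$, so $\mu(F_{2s})\ge\mu(F_s)+c$. In all cases $\rho_n(F)\le\mu(F_{2s})$. By the marriage theorem for measures \cite{St}, $d_\infty(\rho_n,\mu)\le2s$.

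(ii) Transport $\alpha'$ by the kernel that carries $\alpha$ to $\mu$. The result is a measure on $\Sigma$ close to $\mu$, and (i) applies.
\end{proof}

\section{Approximation by Algebraic Operators}\label{s.alg}

The proof of Theorem~\ref{t.alg} has two steps. We first make the operator algebraic except on a block of arbitrarily small trace. Then we deal with that block, using a supply of eigenvalues set aside beforehand. The size of the supply must not depend on the leftover block, and this is what the uniformity in Lemma~\ref{l.cut} provides.

\subsection{Removing All but a Small Block}

We use two results of Haagerup and Schultz \cite[Theorems~1.1 and~8.1]{HS}:
\begin{itemize}
\item For every Borel set $B$ there is a $T$-invariant projection $p$ with $\mu_{pTp}=\mu_T|_B$.
\item The operators $|T^n|^{1/n}$ converge strongly, and the limit has norm at most $r$ if $\mu_T$ is supported in $\{|z|\le r\}$.
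\end{itemize}
The last assertion of the next lemma is the estimate of \cite{AS}, with a worse constant. For the first one we use the Riccati equation of optimal control.

\begin{lemm}\label{l.riccati}
Suppose $\supp\mu_T\subset\DD(0,R)$, and let $\eta>0$. There are $T'$ with $\|T'-T\|\le6R$ and a $T'$-invariant projection $e$ such that $\tau(e)\ge1-\eta$ and $eT'e$ is nilpotent. If $\sigma(T)\subset\DD(0,R)$, then we can take $e=1$.
\end{lemm}

\begin{proof}
Rescale so that $R=1$. By the strong convergence above, there are $s<1$ and projections $p_n$ with $\tau(p_n)\to1$ and $\|T^np_n\|\le s^n$. If $\sigma(T)\subset\DD(0,1)$, we can take $p_n=1$ for large $n$. Fix $n$, and then $\gamma\in(0,1)$, so that
$$\tau(p_n)\ge1-\eta,\qquad(1+\|T\|^2)s^{2n}\le\tfrac12,\qquad\gamma\sum_{k<n}\|T^k\|^2\le\tfrac12.$$
The function $f(t)=t/(1+t)$ is operator monotone. So the sequence $P_0=0$, $P_{k+1}=\gamma+T^*f(P_k)T$ increases to a solution of
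$$P=\gamma+T^*f(P)T,\qquad\gamma\le P\le1+\|T\|^2.$$
Iterating the inequality $P\le\gamma+T^*PT$ gives $p_nPp_n\le1$.

Let $e_0$ be the spectral projection of $P$ for $(1,\infty)$. For $j\ge1$, let $e_j$ be the one for $(4^{-j},4^{1-j}]$. Only finitely many are nonzero. Since $e_0\wedge p_n=0$, the projection $e=1-e_0$ has trace at least $\tau(p_n)$.

For every $i\ge0$ we have $f(P)\ge\frac12 4^{-i}e_i$. Together with $T^*f(P)T\le P$, this gives
$$\|e_iTe_j\|\le3\cdot2^{i-j}\qquad(i\ge0,\ j\ge1).$$
Let $E$ be the sum of the $e_iTe_j$ with $j\ge1$ and $i\le j$. Grouping the terms by the value of $j-i$, we get $\|E\|\le6$. For $j\ge1$, the operator $T'=T-E$ maps $e_j$ into $\sum_{i>j}e_i$.
\end{proof}

\begin{prop}\label{p.most}
For all $T\in\cM$ and $\eta\in(0,1)$ there are $T'$ with $\|T'-T\|<\eta$ and a $T'$-invariant projection $p$ such that $pT'p$ is algebraic and
$$d_\infty\big(\mu_{pT'p},(1-\eta)\mu_T\big)<\eta.$$
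\end{prop}

\begin{proof}
Partition $\sigma(T)$ into finitely many Borel sets $B_i\subset\DD(z_i,\eta/8)$. By the first result quoted from \cite{HS}, $T$ has a triangular form with $\mu_{T_i}=\mu_T|_{B_i}$. Apply Lemma~\ref{l.riccati} to each $T_i-z_i$, with $R=\eta/7$. Then apply Lemma~\ref{l.kernel} with $\alpha=(1-\eta)\sum\mu_T(B_i)\delta_{z_i}$.
\end{proof}

\subsection{Cutting the Spectrum along a Grid}

\begin{lemm}\label{l.cut}
Given a nonempty compact set $K\subset\C$ and $\eps,\kappa>0$, there are $z_1,\dots,z_n\in K$ with the following property. Let $C$ be an element of a $\mathrm{II}_1$ factor $\mathcal N$ such that $\|C\|\le\kappa$, and $\|(C-z)^{-1}\|\le\kappa$ whenever $d(z,K)\ge\eps$. Then
$$C\oplus z_1\oplus\dots\oplus z_n\in M_{n+1}(\mathcal N)$$
is within $10\eps$ of an algebraic operator.
\end{lemm}

The idea is to couple $C$ weakly to long Jordan blocks placed along a grid. Their resolvents amplify the coupling so much that the spectrum is pushed off the grid.

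\begin{proof}
Let $\Gamma$ be the union of the edges of the square lattice $\eps\mathbb Z[i]$. Call an edge \emph{far} if its distance to $K$ is at least $\eps$, and \emph{near} otherwise. There are finitely many near edges, and they lie in $K_{2\eps}$.

\medskip\noindent\emph{An invertible function on the grid.}
Put $U(z)=C-z$ on the far edges, and $U=1$ at the vertices that belong to no far edge. On a near edge with end values $U_0,U_1$, use the polar decomposition to write $U_1U_0^{-1}=e^{iH}e^{H'}$, with $H,H'$ selfadjoint and $\|H\|\le\pi$. Interpolate by $e^{itH}e^{tH'}U_0$.

There is $\kappa'\ge1$, depending only on $K,\eps,\kappa$, such that $U$ is $\kappa'$-Lipschitz on every edge, $\|U^{-1}\|\le\kappa'$ on $\Gamma$, and $\|U(z)\|,\|C-z\|\le\kappa'$ on near edges.

\medskip\noindent\emph{The perturbation.}
Divide every edge into segments of a common length $h$ with $h\kappa'^2<1/4$. Let $Z$ be the set of endpoints of the segments on near edges. Let $L$ be a large multiple of $4$, and let $W$ be the $L\times L$ nilpotent matrix that sends each basis vector to the next. Start from
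$$C\oplus\bigoplus_{a\in Z}(a+hW).$$
Put $b=\sqrt{h(2/3)^L}$. For each $a$, add an entry $b$ going from the space of $C$ to the first coordinate of the block of $a$. Also add an entry $bU(a)$ going from the last coordinate of that block to the space of $C$. Call the result $\tilde C$. For large $L$, it is within $2\eps$ of the direct sum of $C$ and $L$ copies of each $a\in Z$.

By taking the Schur complement, we see that for $z\notin Z$ the operator $\tilde C-z$ is invertible if and only if
$$F(z)=C-z+\sum_{a\in Z}\Big(\frac{2h}{3(z-a)}\Big)^LU(a)$$
is invertible.

\medskip\noindent\emph{The spectrum avoids $\Gamma\setminus Z$.}
Let $z\in\Gamma\setminus Z$, and take a segment containing it. The points of $Z$ that are not endpoints of this segment are at distance at least $h$ from $z$. Their terms tend to $0$ as $L\to\infty$, uniformly in $z$ and $C$. The remaining terms, at most two, have positive coefficients because $4$ divides $L$. If $t\ge0$ is the sum of these coefficients, then
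$$F(z)=C-z+t\big(U(z)+E\big)+o(1),\qquad\|E\|\le\kappa'h<\frac1{4\kappa'}.$$
On a far edge $C-z=U(z)$, so $F(z)/(1+t)$ is within $1/(2\kappa')$ of $U(z)$. On a near edge $t\ge(4/3)^L$, so $F(z)/t$ is within $1/(2\kappa')$ of $U(z)$. In both cases $F(z)$ is invertible, once $L$ exceeds a bound independent of $C$. It is also invertible in a punctured neighborhood of each $a\in Z$, where the term of $a$ dominates.

Thus $\sigma(\tilde C)$ meets $\Gamma$ only at isolated points of $\sigma(\tilde C)$. It therefore splits into finitely many disjoint compact sets, each inside an open disc of radius $\eps$. Apply the last assertion of Lemma~\ref{l.riccati} to the corresponding diagonal blocks, minus the centers of the discs. We find an algebraic operator within $6\eps$ of $\tilde C$. Finally, replace each $a\in Z$ by a nearest point of $K$, which costs $2\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.alg}}

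Let $T\in\cM$, $K=\sigma(T)$ and $\eps>0$. Choose $\kappa$ and $\eps'\in(0,\eps)$ so that every operator within $2\eps'$ of $T$ satisfies the two bounds required of $C$ in Lemma~\ref{l.cut}. Let $z_1,\dots,z_n$ be given by that lemma.

By Lemma~\ref{l.plant}, after a perturbation of size $\eps'$ we have $Tq_i=z_iq_i$ for orthogonal projections $q_i$ of a common trace $t>0$. Let $q=\sum q_i$. Apply Proposition~\ref{p.most} to the adjoint of the block $(1-q)T(1-q)$. After another perturbation of size at most $\eps'$, we get an operator $T'$ that is triangular with respect to projections $q,c,a$, with $aT'a$ algebraic and $0<\tau(c)\le t/2$. The block $C=cT'c$ satisfies the bounds of Lemma~\ref{l.cut}.

By the dimension count there are $q_i'\le q_i$ with $\tau(q_i')=\tau(c)$ and $q_i'T'c=0$. Put $q'=\sum q_i'$. Then $T'$ is triangular with respect to $q-q'$, $q'+c$, $a$. The outer blocks are algebraic, and the middle one is $C\oplus z_1\oplus\dots\oplus z_n$. So $T$ is within $12\eps$ of an algebraic operator. \qed

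\medskip
We will need a version that controls the eigenvalues.

\begin{coro}\label{c.alg}
Let $\|T_1-T\|\le\eps$, and let $Z\subset\sigma(T)$ be finite. There are algebraic operators $A$ with $\|A-T\|\le5\eps$ and $Z\subset\sigma(A)$ whose Brown measures are arbitrarily close to $\mu_{T_1}$ in the weak topology.
\end{coro}

\begin{proof}
Apply Proposition~\ref{p.most} to $T_1$ with a small $\eta<\eps$. We get $T_2$ with $\|T_2-T\|<2\eps$, satisfying \eqref{e.kernel} for some $n$ and some finitely supported $\alpha$ with $d_\infty(\alpha,(1-\eta)\mu_{T_1})<\eta$.

Lemma~\ref{l.plant} gives $T_3$ within $2\eps$ of $T_2$ that has all points of $Z$ as eigenvalues, with $\rank(T_3-T_2)$ as small as we like. The traces of the kernels in \eqref{e.kernel} drop by at most $n\rank(T_3-T_2)$. So by Lemma~\ref{l.kernel}, $T_3$ has an algebraic first block whose Brown measure is at least $(1-\eta)\alpha$ and charges every point of $Z$. Approximate the second block using Theorem~\ref{t.alg}.
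\end{proof}

\section{Mixing Eigenvalues}\label{s.mix}

In this section $\phi$ is the uniform probability measure on a fixed disc centered at $0$. We consider pairs of probability measures related by
\begin{equation}\label{e.flux}
\mu-\nu=\theta*\phi-\theta
\end{equation}
for some finite measure $\theta$. Let us say that $\mu$ is a \emph{full spread} of $\nu$ if, in addition, $\mu$ has no atoms and $\supp\mu$ is connected and contains $\supp\theta$. The section is devoted to the following statement.

\begin{prop}\label{p.mix}
Let $\mu$ be a full spread of $\nu$, and let $A\in\cM$ be algebraic with $d_\infty(\mu_A,\mu)<r$. For every $\eta>0$ there is an algebraic $A'$ with
$$\|A'-A\|<2r\quad\text{and}\quad d_\infty(\mu_{A'},\nu)<\eta.$$
\end{prop}

We first treat normal operators, where the perturbation can be arbitrarily small. The conclusion then passes to operators similar to normal ones, however badly conditioned the similarity is. The general case is reduced to this one block by block.

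\subsection{Elementary Transfers}

An \emph{elementary transfer} replaces a measure $\rho$ by $\rho-\vartheta+\vartheta*\phi$, where $\vartheta\le\rho$. Read backwards, it gathers mass from discs at their centers, like the Robin Hood operations used in \cite{BB}. The next lemma is a discrete Skorokhod embedding; compare \cite{Ro}.

\begin{lemm}\label{l.walk}
Assume \eqref{e.flux}, and let $m=\mu+\theta=\nu+\theta*\phi$.
\begin{itemize}
\item[(i)] There is a sequence $\nu_0=\nu,\nu_1,\dots$ converging to $\mu$ in which each term arises from the previous one by an elementary transfer with $\vartheta\le\theta$.
\item[(ii)] There are a probability measure $\lambda\le m$ with $\supp\lambda=\supp m$ and a measure $\theta'\le\theta$ such that $\lambda-\nu=\theta'*\phi-\theta'$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $g=d\theta/dm$. Define $\alpha_0=\nu$ and $\alpha_{k+1}=(g\alpha_k)*\phi$. By induction, the partial sums of $\sum\alpha_k$ are at most $m$. The difference $m'=m-\sum\alpha_k$ satisfies $m'=(gm')*\phi$. Comparing masses gives $gm'=m'$, so $m'=m'*\phi$. As $m'$ has compact support, $m'=0$.

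Put $\nu_n=\alpha_n+(1-g)\sum_{k<n}\alpha_k$. Then $\nu_{n+1}$ arises from $\nu_n$ by the transfer of $g\alpha_n$, and $\nu_n\to(1-g)m=\mu$. For (ii), take $\lambda=\sum2^{-n-1}\nu_n$ and $\theta'=\sum2^{-k-1}g\alpha_k$, and note that $\alpha_n\le\nu_n\le m$.
\end{proof}

\subsection{Normal Operators}

\begin{lemm}\label{l.normal}
Let $\mu$ be a full spread of $\nu$, and let $N\in\cM$ be normal with $\mu_N=\mu$. There are algebraic operators $A_n\to N$ with $d_\infty(\mu_{A_n},\nu)\to0$.
\end{lemm}

\begin{proof}
The basic model is a slowly varying weighted shift, as in \cite{Be}. Let $W_n$ be the strictly upper triangular $n\times n$ weighted shift with weights $\sqrt{2\min(l,n-l)/n}$, $0<l<n$. Then $\|W_n^*W_n-W_nW_n^*\|\le2/n$. Lin's theorem \cite{Li} says that bounded sequences of matrices with self-commutators tending to $0$ are asymptotically normal. So there are normal matrices $V_n$ with $\|V_n-W_n\|\to0$. The normalized trace of $W_n^{*j}W_n^k$ tends to $\delta_{jk}/(k+1)$. Hence $\mu_{V_n}$ tends to the uniform measure on the unit disc. Multiplying $V_n$ and $W_n$ by a constant, we get $\mu_{V_n}\to\phi$ and $\sigma(V_n)\subset(\supp\phi)_{o(1)}$.

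Let $\Sigma=\supp\mu$. By \eqref{e.flux}, it contains the supports of $\nu$ and $\theta*\phi$. Let $\cS$ be the set of probability measures $\rho$ on $\Sigma$ for which there are matrices $A_n$ and normal matrices $B_n$ with
$$\|A_n-B_n\|\to0,\quad d_\infty(\mu_{A_n},\nu)\to0,\quad\mu_{B_n}\to\rho,\quad\sigma(B_n)\subset\Sigma_{o(1)}.$$
This set is weakly closed. Diagonal matrices show that it contains $\nu$.

We claim that $\cS$ is stable under transfers with $\vartheta\le\theta$. Take $\rho$, $A_n$, $B_n$ as above, and $\vartheta\le\rho$. Transport $\vartheta$ by couplings of $\rho$ and $\mu_{B_n}$ that concentrate near the diagonal, and discard the mass that moves far. This gives $\vartheta_n\le\mu_{B_n}$ with $\vartheta_n\to\vartheta$ and $\supp\vartheta_n\subset(\supp\vartheta)_{o(1)}$. We may take its masses rational. After replacing $A_n,B_n$ by direct sums of copies, $\vartheta_n$ is the distribution of $B_n$ on a projection $e_n$ that commutes with $B_n$. Put
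$$A_n'=A_n\otimes1+e_n\otimes W_n,\qquad B_n'=B_n\otimes1+e_n\otimes V_n.$$
The matrix $A_n'$ is block triangular with all diagonal blocks equal to $A_n$, so $\mu_{A_n'}=\mu_{A_n}$. The matrix $B_n'$ is normal, with distribution $\mu_{B_n}-\vartheta_n+\vartheta_n*\mu_{V_n}$ and with spectrum in $\Sigma_{o(1)}$. Also $\|A_n'-B_n'\|\to0$. This proves the claim.

By Lemma~\ref{l.walk}, $\mu\in\cS$. For the corresponding matrices, Lemma~\ref{l.match} gives $d_\infty(\mu_{B_n},\mu)\to0$. Embed the matrix algebras unitally in $\cM$, and conjugate by unitaries so that $B_n\to N$.
\end{proof}

\subsection{Operators with a Normal Summand}

Call an algebraic operator \emph{split} if it is an orthogonal direct sum $D\oplus B$, where $D$ is normal and $\sigma(B)\subset\sigma(D)$. The summand $B$ may be absent.

\begin{lemm}\label{l.split}
Proposition~\ref{p.mix} holds for split operators, with $r$ in place of $2r$.
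\end{lemm}

\begin{proof}
Write $D=\sum z_jq_j$, and put $B$ in triangular form with scalar blocks $z_jb_j$. Allowing repeated $z_j$ and zero projections $b_j$, we can use the same indices for both and have every $q_j\ne0$.

For some $r'<r$ we have $\mu=\sum\mu_j$, where $\mu_j$ has mass $\tau(q_j+b_j)$ and lives on the closed disc of radius $r'$ about $z_j$. These discs cut the plane into finitely many cells. Since $\mu$ has no atoms, we can redistribute the mass inside each cell to make the $\mu_j$ mutually singular. As $\tau(q_j)>0$, there are then disjoint compact sets $F_j$ with $\mu_j(F_j)\ge\tau(b_j)$. Choose $\beta_j\le\mu_j|_{F_j}$ of mass $\tau(b_j)$.

Replace $z_jb_j$ by a normal operator with distribution $\beta_j$, and $z_jq_j$ by one with distribution $\mu_j-\beta_j$. This changes $A$ by at most $r'$. The diagonal blocks of the new $B$ have disjoint spectra. So the new operator has the form $SNS^{-1}$, where $N$ is normal and $\mu_N=\mu$. With $A_n$ as in Lemma~\ref{l.normal}, take $A'=SA_nS^{-1}$ for large $n$.
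\end{proof}

\begin{lemm}\label{l.seed}
Every algebraic operator has triangular forms with three diagonal blocks in which the middle block is split and the outer ones have arbitrarily small trace (possibly zero).
\end{lemm}

\begin{proof}
Write $A=\sum z_jp_j+X$ with $X=\sum_{i<j}X_{ij}$ and $X_{ij}=p_iAp_j$. Let $\mathcal Y$ be the finite set of all products of one or more of the $X_{ij}$. For small $t>0$, the dimension count lets us successively choose $q_j\le p_j$ of trace $t$ with $q_iYq_j=0$ for all $i<j$ and $Y\in\mathcal Y$. Then $q=\sum q_j$ satisfies $qYq=0$ for all $Y\in\mathcal Y$.

Let $e_-$ be the join of the ranges of the $Yq$, and $e_+$ the join of the ranges of the $Y^*q$. Since $\mathcal Y$ is closed under products, $e_-,q,e_+$ are mutually orthogonal. They commute with the $p_j$ and have trace $O(t)$. Moreover $X$ maps $e_-+q$ into $e_-$, and $X^*$ maps $e_++q$ into $e_+$.

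Put $b=1-e_--q-e_+$. Then $A$ is triangular with respect to $e_-$, $q+b$, $e_+$, and the middle block is $\sum z_jq_j\oplus bAb$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.mix}}

Let $z_i$ be the distinct eigenvalues of $A$. For small $\delta>0$, choose orthogonal projections $q_i\le\ker(A-z_i)$ of trace $\delta\mu_A(\{z_i\})$. Their sum $q$ is invariant, and the first block $\sum z_iq_i$ is normal. We keep it in reserve. The second block is algebraic with Brown measure $(1-\delta)\mu_A$.

Apply Lemma~\ref{l.seed} to the second block. Let $\vartheta$ be the total Brown measure of the two outer blocks it produces; we take $|\vartheta|$ very small compared with all $\tau(q_i)$. By Lemma~\ref{l.match}(ii), Lemma~\ref{l.split} applies to the middle block. A perturbation of size less than $r$ makes its Brown measure $\eta$-close to a multiple of $\nu$. Call the whole perturbed operator $A_1$.

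Now reorder the second block by Lemma~\ref{l.kernel}. Then $A_1$ is triangular with respect to projections $q,c,a$, where $cA_1c$ has Brown measure $\vartheta$, and $aA_1a$ has Brown measure $\eta$-close to a multiple of $\nu$. By the dimension count there are $q_i'\le q_i$ with $\tau(q_i')=\tau(q_i)/2$ and $q_i'A_1c=0$. Put $q'=\sum q_i'$.

The operator $A_1$ is triangular with respect to $q-q'$, $q'+c$, $a$. The first two blocks are split, with Brown measures $\frac\delta2\mu_A$ and $\frac\delta2\mu_A+\vartheta$. By Lemma~\ref{l.match}(ii), Lemma~\ref{l.split} applies to both. After a second perturbation of size less than $r$, all three blocks are algebraic, with Brown measures $\eta$-close to multiples of $\nu$. \qed

\section{Separating Eigenvalues}\label{s.sep}

Proposition~\ref{p.mix} needs a Brown measure that is close to a full spread in the distance $d_\infty$, whereas Corollary~\ref{c.alg} only gives weak approximation. To absorb the errors we create some room, by raising the potential near every point of the spectrum.

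Raising it near one point is easy. As in \cite[Section~5]{BB}, the difficulty is to do so at several places at once without cancellations, and we solve it by averaging. For matrices, random perturbations were used for a related purpose by \'Sniady \cite{Sn}.

\begin{prop}\label{p.raise}
Let $K=\sigma(T)$. Let $s,\eps>0$ be such that every operator within $\eps$ of $T$ has spectrum in $K_s$. Then some weak limit $\bar\mu$ of Brown measures of such operators has the following properties:
\begin{itemize}
\item $u_{\bar\mu}\ge u_T$, with equality outside $K_s$;
\item every point of $K$ is within $s$ of the support of the distribution $u_{\bar\mu}-u_T$.
\end{itemize}
\end{prop}

\begin{proof}
Take points $z_1,\dots,z_m$ that are $s/2$-dense in $K$, and let $\eps'=\eps/m$. Write $T-z_j=v_j|T-z_j|$ with $v_j$ unitary. The spectral projection of $|T-z_j|$ for $[0,\eps')$ is nonzero. Split it into $n$ projections $q_{jl}$ of equal trace that commute with $|T-z_j|$. This can be done in a maximal abelian subalgebra, which is diffuse. For $\zeta\in\C^{mn}$ put
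$$T(\zeta)=T+\eps'\sum_{j,l}\zeta_{jl}\,v_jq_{jl}.$$
On the closed unit polydisc we have $\|T(\zeta)-T\|\le\eps$. Let the $\zeta_{jl}$ be independent and uniform on the unit circle. Let $\bar\mu_n=\mathbb E\mu_{T(\zeta)}$, whose potential is $\bar u_n=\mathbb Eu_{T(\zeta)}$. Pass to a subsequence along which $\bar\mu_n$ converges to some $\bar\mu$.

\medskip\noindent\emph{The average potential is raised.}
By plurisubharmonicity, $\bar u_n\ge u_T$, with equality outside $K_s$. This gives the first property.

At $z_j$, use the submean inequality only in the variables $\zeta_{j'l}$ with $j'\ne j$. Since $\mathbb E\log|t+\eps'\zeta_{jl}|=\log\max(t,\eps')$ for $t\ge0$, we get
$$\bar u_n(z_j)\ge\mathbb E\log\Delta\Big(|T-z_j|+\eps'\sum_l\zeta_{jl}q_{jl}\Big)=\tau\big(\log\max(|T-z_j|,\eps')\big)=:c_j.$$
The number $c_j$ does not depend on $n$, and $c_j>u_T(z_j)$. The mean of $\bar u_n$ over any disc centered at $z_j$ is at least $c_j$, and the same then holds for $u_{\bar\mu}$. The mean of $u_T$ over a small such disc is less than $c_j$. This gives the second property.

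\medskip\noindent\emph{Most $\zeta$ are close to the average.}
Fix $z$ with $u_T(z)>-\infty$. The function $F(\zeta)=u_{T(\zeta)}(z)$ is bounded above on the torus and has finite mean. Freeze all variables but one, $\xi=\zeta_{jl}$, and write $q=q_{jl}$. For almost all frozen values we obtain a subharmonic function $g(\xi)=\log\Delta(B+\xi Eq)\not\equiv-\infty$, for certain operators $B,E$. From
$$B+\xi Eq=\big(B(1-q)+(\xi^{-1}B+E)q\big)(1-q+\xi q)$$
we get $g(\xi)\le\tau(q)\log^+|\xi|+O(1)$. By the representation of subharmonic functions of logarithmic growth \cite[Chapter~4]{HK},
$$g(\xi)=\text{const}+\int\log\frac{|\xi-\xi'|}{\max(1,|\xi'|)}\,d\rho(\xi'),$$
where $\rho$ is a positive measure on $\C$, not necessarily compactly supported, of mass at most $\tau(q)\le1/n$. The integrand is bounded in $L^2$ of the unit circle, uniformly in $\xi'$. So the variance of $g$ on the circle is at most $c/n^2$, for an absolute constant $c$.

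The Efron--Stein inequality \cite[Theorem~3.1]{BLM} bounds the variance of a function of independent variables by the sum of its expected variances in each variable. Apply it to $\max(F,-M)$ and let $M\to\infty$. We get $\operatorname{Var}F\le cm/n$.

Thus $\mathbb E|u_{T(\zeta)}(z)-\bar u_n(z)|\le\sqrt{cm/n}$ for almost every $z$. Integrating over $K_s$, we find for each $n$ a point $\zeta$ of the torus such that $\|u_{T(\zeta)}-\bar u_n\|_{L^1(\C)}\to0$. The Brown measures of these operators converge to $\bar\mu$.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.proof}

Clearly (c) implies (b). Assume (b). Along a subsequence, $u_{T_n}\to u_\nu$ almost everywhere. By semicontinuity, $\limsup u_{T_n}(z)\le u_T(z)$, and $u_{T_n}(z)\to u_T(z)$ for $z\notin\sigma(T)$. So (a) holds.

Now assume (a), and let $r>0$. We will find an algebraic $A''$ such that
\begin{equation}\label{e.goal}
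\|A''-T\|<13r\quad\text{and}\quad d_\infty(\mu_{A''},\nu)<2r.
\end{equation}
This implies (c). Indeed, put $A''$ in triangular form with scalar diagonal blocks, and split $\nu$ among the blocks according to a coupling. Replace each scalar by a normal operator distributed as its share of $\nu$. This costs less than $2r$ and makes the Brown measure equal to $\nu$. If $\nu$ has finite support, the result is algebraic.

\medskip\noindent\emph{Part 0: Reduction to a connected neighborhood.}
Let $K=\sigma(T)$. The function $u_T-u_\nu$ vanishes outside $K$, so $\supp\nu\subset K$. The finitely many components of $K_{r/2}$ divide $K$ into compact pieces.

For a piece $K'$, the function $(u_T-u_\nu)1_{K'}$ has compact support and Laplacian $2\pi(\mu_T-\nu)|_{K'}$. So $\mu_T|_{K'}$ and $\nu|_{K'}$ have the same mass, and this function is the difference of their potentials. Therefore (a) holds for each diagonal block of the Riesz triangular form, with the corresponding part of $\nu$. Treating the blocks separately, we may assume that $K_{r/2}$ is connected.

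\medskip\noindent\emph{Part 1: Making room.}
Choose $\eps<r/5$ so that every operator within $5\eps$ of $T$ has spectrum in $K_{r/4}$. Let $\bar\mu$ be given by Proposition~\ref{p.raise} with $s=r/4$. The function $w=u_{\bar\mu}-u_\nu$ is nonnegative almost everywhere. Its support is contained in $K_{r/4}$ and comes within $r/4$ of every point of $K$.

Let $\phi$ be the uniform probability measure on $\DD(0,r)$. The function $k(z)=u_\phi(z)-\log|z|$ is positive in that disc and zero outside. Put $c=\int k$, and define
$$\mu^*=\bar\mu*(k/c),\qquad\nu^*=\nu*(k/c),\qquad\theta=w/c,$$
where densities are identified with measures. Computing $\nabla^2(w*k)$ in two ways gives
$$\mu^*-\nu^*=\theta*\phi-\theta.$$
Let $\Sigma=\supp(\nu^*+\theta*\phi)=(\supp\nu\cup\supp\theta)_r$. Then $K_{r/2}\subset\Sigma\subset K_{2r}$. The set $\Sigma$ is a union of discs that meet $K$, so it is connected.

Lemma~\ref{l.walk}(ii) gives an absolutely continuous probability measure $\lambda$ with support $\Sigma$, and $\theta'\le\theta$, such that
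$$\lambda-\nu^*=\theta'*\phi-\theta',\qquad\mu^*-\lambda=(\theta-\theta')*\phi-(\theta-\theta').$$
So $\lambda$ is a full spread of $\nu^*$. Also, every convex combination of $\mu^*$ and $\lambda$ that gives positive weight to $\lambda$ is a full spread of $\lambda$.

By Lemma~\ref{l.match}(i), we can fix $\eta\in(0,1)$ such that every probability measure $\rho$ on $\Sigma$ satisfies
\begin{equation}\label{e.room}
\rho\ge(1-\eta)^2\lambda\quad\Longrightarrow\quad d_\infty(\rho,\lambda)<r.
\end{equation}

\medskip\noindent\emph{Part 2: Passing to an algebraic operator.}
Partition a neighborhood of $K_{r/4}$ into finitely many sets $Q$ of diameter less than $r$ with $\bar\mu$-null boundaries. By Corollary~\ref{c.alg}, there is an algebraic $A$ such that $\|A-T\|\le5\eps$, the set $\sigma(A)$ contains an $r$-dense subset of $K$, and $\mu_A(Q)\ge(1-\eta)\bar\mu(Q)$ for all $Q$. Note that $\sigma(A)\subset K_{r/4}\subset\Sigma$.

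Choose $\alpha'\le(1-\eta)\mu_A$ with $\alpha'(Q)=(1-\eta)^2\bar\mu(Q)$ for all $Q$. Then $d_\infty(\alpha',(1-\eta)^2\mu^*)\le2r$. Every point of $\Sigma$ is within $3r$ of an atom of $\mu_A$. So for small $\beta>0$ there is $\alpha''\le\eta\mu_A$ with $d_\infty(\alpha'',\beta\lambda)\le3r$. The measure $\alpha=\alpha'+\alpha''\le\mu_A$ satisfies
$$d_\infty\big(\alpha,\,(1-\eta)^2\mu^*+\beta\lambda\big)<4r.$$

\medskip\noindent\emph{Part 3: Mixing twice.}
By Lemma~\ref{l.kernel}, $A$ has a first block with Brown measure $\alpha$. Apply Proposition~\ref{p.mix} to this block, with target $\lambda$. We get an algebraic $A'$ with $\|A'-A\|<8r$ and
$$d_\infty(\mu_{A'},\rho)<r,\qquad\text{where }\rho=|\alpha|\lambda+(\mu_A-\alpha).$$
By \eqref{e.room}, $d_\infty(\mu_{A'},\lambda)<2r$.

Now apply Proposition~\ref{p.mix} to the whole of $A'$, with target $\nu^*$. We get an algebraic $A''$ with $\|A''-A'\|<4r$ and $d_\infty(\mu_{A''},\nu^*)<r$. Since $d_\infty(\nu^*,\nu)\le r$, this proves \eqref{e.goal} and the theorem. \qed

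\section{Immediate Applications}\label{s.corol}

\begin{proof}[Proof of Theorem~\ref{t.nil}]
The nilpotent operators are exactly the algebraic operators with Brown measure $\delta_0$. The potential of $\delta_0$ is $\log|z|$. Apply Theorem~\ref{t.main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.normal}]
Suppose that $N$ is a limit of nilpotents. Then $w=u_N-\log|z|$ is nonnegative and supported in $\sigma(N)$, and in particular $0\in\sigma(N)$. If $f$ is smooth and subharmonic near $\sigma(N)$, then
$$\int f\,d\mu_N-f(0)=\frac1{2\pi}\int w\,\nabla^2f\ge0.$$
A general $f$ is a decreasing limit of smooth ones. Conversely, the conditions of Theorem~\ref{t.nil} follow by taking $f=\log|z-\cdot\,|$ and, when $z\notin\sigma(N)$, also its negative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.examples}]
In the first case $\Delta(T-z)=|z|$ for all $z$. In the second case $u_T(z)=\int\log\max(|z|,|z'|)\,d\mu_T(z')$. This is at least $\log|z|$, with equality outside the disc.
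\end{proof}

\begin{rema}
We can now justify the claim about moments made in the introduction. Let $\phi$ be normalized area on the unit disc, let $0<|a|<1$, and put $h(z)=2\operatorname{Re}(1-\bar az)^{-2}-1$. By the reproducing property of the Bergman kernel, $\int z^kh\,d\phi=a^k$ for all $k\ge0$. For small $t>0$, take a normal $N$ with distribution $t\delta_a+(1-th)\phi$. Its spectrum is the closed disc, and $\tau(N^k)=0$ for all $k\ge1$. However $\Delta(N-a)=0<|a|$, so $N$ is not a limit of nilpotents.
\end{rema}

Our arguments use that every point of the spectrum has approximate eigenspaces of positive trace. For a sequence of $n\times n$ matrices, such spaces may have dimension $o(n)$, so the following is not covered.

\begin{ques}
Does the analogue of Theorem~\ref{t.nil} hold for bounded sequences of matrices, with the spectrum replaced by the limiting pseudospectrum?
\end{ques}

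\end{document}
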